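\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\B}{\mathcal B}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\s}{\mathfrak s}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Nichols algebras of finite growth for a class of\\ triangular braidings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finite dimensional Yetter--Drinfel'd modules over abelian groups whose Nichols algebra has finite Gelfand--Kirillov dimension, provided that no indecomposable summand of dimension greater than one is acted on by its own degree with eigenvalue $-1$. This includes all cases in which the Nichols algebra is a domain. The answer contains a family for every semisimple Lie algebra, and shows that the published classification for sums of blocks and points is incomplete.
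\end{abstract}

\section{Introduction}

Two subjects meet in this paper. The first is the growth of pointed Hopf algebras. A pointed Hopf algebra of finite Gelfand--Kirillov dimension determines a Yetter--Drinfel'd module $V$ over its group of grouplikes, and the Nichols algebra $\B(V)$ again has finite Gelfand--Kirillov dimension. Any classification therefore starts by asking which $V$ have this property. The question is open even for abelian groups; see the survey \cite{A}.

The second is triangular braidings. An abelian group need not act diagonally on $V$, but it always acts by triangular matrices. Ufer \cite{U} extended Kharchenko's PBW theorem \cite{Kh} from diagonal to triangular braidings. His theorem does not say how many PBW generators there are, and this is what one has to know in order to compute growth.

For diagonal braidings the question is answered. Angiono and Garc\'ia Iglesias \cite{AG} proved that finite growth is equivalent to finiteness of the root system, and Heckenberger \cite{H} listed the finite root systems. The generic case goes back to Rosso \cite{R}; see also \cite{AA}. The main reference beyond the diagonal case is the memoir of Andruskiewitsch, Angiono and Heckenberger \cite{AAH}. It treats direct sums of points and of blocks, a block being a summand on which its own degree acts as one Jordan block. The remaining summands are called pale blocks. They have been analysed for $\dim V=3$ in \cite{AAH} and for $\dim V=4$ in \cite{AAM}.

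Our main result, theorem \ref{main}, solves the problem in all dimensions when the eigenvalue $-1$ is confined to one dimensional summands. The summands of higher dimension must then be Jordan planes. Their mutual action must be given by the Cartan matrix of a semisimple Lie algebra $\g$. Each point determines a finite dimensional simple $\g$-module, and the sum $W$ of these modules carries a diagonal braiding whose root system must be finite. These conditions are also sufficient, and
\[ \GK\B(V)=\dim\g-\operatorname{rk}\g+\GK\B(W). \]
As a consequence we find all Nichols algebras over abelian groups that are domains of finite growth (corollary \ref{domains}).

This result disagrees with \cite[Theorem 7.1]{AAH}. That theorem states that two blocks give finite growth only if the square of the braiding between them is the identity, which would allow only $\g=\mathfrak{sl}_2\times\dots\times\mathfrak{sl}_2$. Already $\g=\mathfrak{sl}_3$ gives a counterexample, with $\dim V=4$ and $\GK\B(V)=6$. We write it out in section \ref{examples}, together with an independent check of its relations. The two results of \cite{AAH} that we use, on a single block and on a pale block with one point, do not depend on that theorem.

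The method resembles that of \cite{U}, from which we take the notion of a diagonal component. There the braiding is split into its diagonal component and a remainder, and commutators are formed with the diagonal component alone. Their coproduct is primitive up to an error term, and relations are excluded by applying linear forms to the left tensor factor of this term. We show that, if the remainder has square zero, the error term can be written down exactly. The commutators span the positive part of a Lie superalgebra, and the linear forms make up its negative part. The resulting Hopf algebra is a bicrossproduct in the sense of Majid \cite{M}, of the kind used by Connes and Moscovici \cite{CM}. For $\mathfrak{sl}_2$ it appears in \cite{HM}, and a link between the Jordan plane and $\mathfrak{sl}_2$ was found in \cite{AP}. Separating the points from the blocks by a bosonization is a technique of \cite{HS,AAH}.

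The construction also covers many summands with eigenvalue $-1$, and gives pale blocks of every dimension. For these we obtain a necessary and sufficient criterion (corollary \ref{criterion}) rather than a list. Remark \ref{left} says which cases remain open.

Section \ref{triang} fixes notation and quotes the results we need. Section \ref{lie} attaches a Lie superalgebra to the braiding, and section \ref{comult} studies the comultiplication of the associated bicrossproduct. In section \ref{hilbert} we compute the Hilbert series of $\B(V)$. The classification is proved in section \ref{class} and applied to domains in section \ref{appl}. Section \ref{examples} contains examples.

The ground field $k$ is algebraically closed of characteristic zero.

\section{Triangular braidings over abelian groups}\label{triang}

The Nichols algebra $\B(V)$ of a braided vector space $(V,c)$ is the connected graded braided Hopf algebra that is generated by its degree one part $V$ and has no other primitive elements \cite{AS}. The Nichols algebra of a braided subspace is a subalgebra of $\B(V)$. We will recognize Nichols algebras as follows.

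\begin{rem}\label{recog}
Let $A$ be an $\mathbb N_0$-graded Hopf algebra such that $A(0)=kG$ is the group algebra of an abelian group. Then $A=R\#kG$, where $R$ is the algebra of right coinvariants. Call $a\in A$ \emph{skew primitive} if $\Delta(a)=a\otimes1+g\otimes a$ for some $g\in G$. Suppose that $A$ is generated by $A(0)+A(1)$ and has no nonzero homogeneous skew primitive element of degree at least two. Then $R=\B(R(1))$. The same holds in the category of super vector spaces, where the braiding of $R(1)$ includes the usual sign.
\end{rem}

From now on $V$ is a finite dimensional Yetter--Drinfel'd module over an abelian group. The braiding only involves the subgroup generated by the degrees that occur in $V$. We decompose
\[ V=\bigoplus_{i\in I}V_i \]
into indecomposable Yetter--Drinfel'd modules over this subgroup. Without changing the braiding we may take the group to be the free abelian group $\Gamma$ with basis $(g_i)_{i\in I}$, and $V_i$ to have degree $g_i$. The element $g_i$ acts on $V_j$ as $q_{ij}(1+N_i)$. Here $q_{ij}\in k^\times$, and the $N_i$ are commuting nilpotent endomorphisms of $V$ that preserve every $V_j$. Thus
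\[ c(u\otimes v)=q_{ij}\,(v+N_iv)\otimes u\qquad(u\in V_i,\ v\in V_j). \]
In a basis that makes the $N_i$ strictly triangular, $c$ is triangular in the sense of \cite{U}. Its diagonal component has the coefficients $q_{ij}$.

\begin{defn}
The summand $V_i$ is a \emph{point} if $\dim V_i=1$, and \emph{thick} otherwise. We write $J$ for the set of indices of the points and $T=I\setminus J$.
\end{defn}

The algebra $\B(V)$ is graded by $\Z^I$, with $V_i$ in degree $\alpha_i$, the $i$-th basis vector. The \emph{height} of $\sum n_i\alpha_i$ is $\sum n_i$.

\begin{rem}\label{twist}
We may replace $(q_{ij})$ by any matrix with the same entries $q_{ii}$ and the same products $q_{ij}q_{ji}$. The two matrices differ by $\sigma(\alpha_i,\alpha_j)\sigma(\alpha_j,\alpha_i)^{-1}$ for a bicharacter $\sigma$ of $\Z^I$. Rescaling $V_{i_1}\otimes\dots\otimes V_{i_n}$ by $\prod_{a<b}\sigma(\alpha_{i_a},\alpha_{i_b})$ intertwines the two braid group actions. So the two Nichols algebras are twists of each other by $\sigma$; compare \cite{AS}. They have the same Hilbert series. Since $\Z^I$ can be ordered, one is a domain if and only if the other is.
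\end{rem}

A diagonal braiding has a \emph{finite root system} if the PBW basis of \cite{Kh} for its Nichols algebra has finitely many generators. The following facts are known.

\begin{prop}\label{known}
\begin{enumerate}
\item \textup{\cite{AG}} A finite dimensional braided vector space of diagonal type has a Nichols algebra of finite Gelfand--Kirillov dimension if and only if its root system is finite. In particular the dimension is infinite if $q_{11}$ is $1$ or not a root of unity, and $q_{12}q_{21}\neq q_{11}^{-n}$ for all $n\ge0$.
\item \textup{\cite[Theorem 1.2]{AAH}} Let $V=V_1$ be thick, and let $g_1$ act as a single Jordan block. Then $\GK\B(V)<\infty$ if and only if $\dim V=2$ and $q_{11}=\pm1$.
\item \textup{\cite[Theorem 8.1]{AAH}} Let $V=V_1\oplus V_2$ with $\dim V_1=2$, $\dim V_2=1$, $N_1=0$ and $N_2\ne0$. If $\GK\B(V)<\infty$, then $q_{11}=-1$.
\end{enumerate}
\end{prop}

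\section{The Lie superalgebra of a braiding}\label{lie}

\begin{defn}\label{lietype}
We say that $V$ is \emph{of Lie type} if for every $i\in T$
\begin{enumerate}
\item $q_{ii}=\pm1$,
\item $q_{ij}q_{ji}=1$ for all $j\in I\setminus\{i\}$,
\item $N_jN_lV_i=0$ for all $j,l\in I$.
\end{enumerate}
\end{defn}

No condition is imposed on the braiding between the points.

Until the end of section \ref{hilbert} we assume that $V$ is of Lie type. Declare $V_i$ odd if $i\in T$ and $q_{ii}=-1$, and even otherwise. By remark \ref{twist} we may assume that, whenever $i$ or $j$ lies in $T$, the scalar $q_{ij}$ is $-1$ if both summands are odd and $1$ otherwise. All constructions below take place in super vector spaces. Formulas are written for even elements and are to be read with the sign rule.

For $i\in T$ put $X_i=\sum_jN_jV_i$ and choose a complement $Y_i$ in $V_i$. Each $N_j$ maps $Y_i$ to $X_i$ and kills $X_i$. Put $X=\bigoplus X_i$ and $Y=\bigoplus Y_i$. Let $\h=k^I$ be the abelian Lie algebra with coordinate functions $\alpha_j$, $j\in I$. For $h\in\h$, $y\in Y_i$ and $\xi\in X_i^*$ define $[h,y]$, $[h,\xi]$ and $[y,\xi]\in\h$ by
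\begin{equation}\label{local}
[h,y]=\alpha_i(h)y,\qquad[h,\xi]=-\alpha_i(h)\xi,\qquad\alpha_j([y,\xi])=\xi(N_jy).
\end{equation}
Put $[Y_i,X_l^*]=0$ for $i\ne l$. Then $X^*\oplus\h\oplus Y$ is a local Lie superalgebra.

\begin{defn}
Let $\s=\s^-\oplus\h\oplus\s^+$ be the minimal graded Lie superalgebra with this local part \cite[\S1.2.2]{K1}.
\end{defn}

It is graded by $\Z^I$. The subalgebra $\s^+$ is generated by $Y$, and $\s^-$ by $X^*$. Minimality means:
\begin{itemize}
\item[(M)] An element of $\s^+$ of height $n\ge2$ that commutes with $X^*$ is zero. An element of $\s^-$ of height $-n\le-2$ that commutes with $Y$ is zero.
\end{itemize}

For $j\in J$ let $L_j$ be the simple graded $\s$-module generated by an even vector $z_j$ of weight $\alpha_j$ with $\s^-z_j=0$. It equals $U(\s^+)z_j$, and its only vectors killed by $\s^-$ are the multiples of $z_j$.

\begin{defn}\label{defW}
Let $W=\bigoplus_{j\in J}L_j$, with the braiding
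\[ w\otimes w'\longmapsto(-1)^{|w||w'|}q_{jl}\;w'\otimes w\qquad(w\in L_j,\ w'\in L_l). \]
\end{defn}

This braiding is diagonal in any homogeneous basis of the $L_j$. The space $W$ may be infinite dimensional, but its $\Z^I$-homogeneous components are finite dimensional.

\section{The comultiplication in a bicrossproduct}\label{comult}

Put $\bb=\h\oplus\s^-$ and $U=U(\s)$, so that $U=U(\bb)\oplus U\s^+$. The right adjoint action of $U(\bb)$ on $\s$ induces an action on $\s/\bb\cong\s^+$, which we write $y\mapsto y^b$. From $yb=b_{(1)}\,(Sb_{(2)}\,y\,b_{(3)})$ we obtain
\begin{equation}\label{straighten}
yb=y\triangleright b+b_{(1)}\,y^{b_{(2)}}\qquad(y\in\s^+,\ b\in U(\bb)),
\end{equation}
with a unique element $y\triangleright b\in U(\bb)$. Its counit is zero.

For $\lambda\in\Z^I$ let $F_\lambda$ be the graded dual of the Verma module
\[ U\Big/\Big(U\s^++\sum_{h\in\h}U(h-\lambda(h))\Big), \]
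and put $F=\bigoplus_\lambda F_\lambda$. The elements of $F$ are linear forms on $U$ that vanish on $U\s^+$, so they are determined by their restrictions to $U(\bb)$. With the structure dual to that of $U(\bb)$, the space $F$ is a commutative Hopf algebra. We identify $g_i\in\Gamma$ with the character of $U(\bb)$ that restricts to $-\alpha_i$ on $\h$. Then $F=F_0\otimes k\Gamma$, and restriction identifies $F_0$ with the graded dual of $U(\s^-)$. An element $f$ has degree $\beta$ if it vanishes on $U(\s^-)_{-\gamma}U(\h)$ for all $\gamma\ne\beta$.

The Lie superalgebra $\s^+$ acts on $F$ by the derivations
\[ (\partial_yf)(u)=-f(yu), \]
which preserve each $F_\lambda$. For $b\in U(\bb)$ we have $(\partial_yf)(b)=-f(y\triangleright b)$. In the other direction, $F$ coacts on $\s^+$ by $y^b=y_{(-1)}(b)\,y_{(0)}$. Let
\[ H=F\rtimes U(\s^+),\qquad [y,f]=\partial_yf . \]

The next lemma is a case of the bicrossproduct construction \cite[Chapter 6]{M}. We include the verification to fix the conventions.

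\begin{lem}\label{hopf}
$H$ is a $\Z^I$-graded Hopf algebra with degree zero part $k\Gamma$. It contains $F$ as a Hopf subalgebra, and
\begin{equation}\label{coprod}
\Delta(y)=y\otimes1+y_{(-1)}\otimes y_{(0)}\qquad(y\in\s^+).
\end{equation}
\end{lem}

\begin{proof}
Let $b,b'\in U(\bb)$. Multiply \eqref{straighten} on the right by $b'$ and apply $f$. This gives
\begin{equation}\label{dcoprod}
\Delta(\partial_yf)=\partial_yf_{(1)}\otimes f_{(2)}+y_{(-1)}f_{(1)}\otimes\partial_{y_{(0)}}f_{(2)},
\end{equation}
and the right hand side equals $[\Delta(y),\Delta(f)]$.

Next compute in the right $U$-module $U/U(\bb)^+U\cong U(\s^+)$. By \eqref{straighten} the class of $yb$ is $y^b$, and the class of $yy'b$ is $y^{y'\triangleright b}+y^{b_{(1)}}y'^{\,b_{(2)}}$. Therefore
\[ [y,y']^b=[y^{b_{(1)}},y'^{\,b_{(2)}}]+y^{y'\triangleright b}-y'^{\,y\triangleright b}. \]
On the other hand $[\Delta(y),\Delta(y')]-[y,y']\otimes1$ equals
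\[ y_{(-1)}y'_{(-1)}\otimes[y_{(0)},y'_{(0)}]-\partial_{y'}y_{(-1)}\otimes y_{(0)}+\partial_yy'_{(-1)}\otimes y'_{(0)}. \]
Evaluating the first tensor factor at $b$ gives the same expression. Thus $\Delta([y,y'])=[\Delta(y),\Delta(y')]$, and $\Delta$ extends to an algebra map.

Coassociativity and the counit axiom hold on the generators. So $H$ is a graded bialgebra. Its degree zero part is a Hopf algebra, hence so is $H$.
\end{proof}

Formula \eqref{coprod} is the exact expression for the coproduct of an iterated commutator mentioned in the introduction. We now show that $H$ has the properties required in remark \ref{recog}.

\begin{lem}\label{degone}
For $i\in T$, the coinvariants of $H$ of degree $\alpha_i$ can be identified with $V_i$ in such a way that
\[ \Delta(v)=v\otimes1+g_i\otimes v,\qquad g_jvg_j^{-1}=v+N_jv\qquad(v\in V_i,\ j\in I). \]
\end{lem}

\begin{proof}
These coinvariants are the sum of $Y_i$ and the component of $F_0$ of degree $\alpha_i$. The latter is dual to $X_i^*$. For $x$ in this component we have $x(\xi h)=0$ and $x(h\xi)=-\alpha_i(h)x(\xi)$, which gives the formula for $\Delta(x)$. For $y\in Y_i$ we have $y^h=-\alpha_i(h)y$ and $y^\xi=0$, which gives the formula for $\Delta(y)$.

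Conjugation by $g_j$ fixes $x$, as $F$ is commutative. Furthermore
\[ g_jyg_j^{-1}-y=-(\partial_yg_j)g_j^{-1} \]
lies in $F_0$ and has degree $\alpha_i$. By \eqref{local} its value at $\xi\in X_i^*$ is
\[ g_j(y\xi)=g_j([y,\xi])=-\xi(N_jy). \]
The sign depends at most on $i$, and we absorb it into the identification with $X_i$.
\end{proof}

\begin{lem}\label{prim}
$H$ has no nonzero homogeneous skew primitive element of height $n\ge2$.
\end{lem}

\begin{proof}
Let $r$ have height $n$ and satisfy $\Delta(r)=r\otimes1+g\otimes r$. The map $\pi(fu)=\varepsilon(f)u$ is a Hopf algebra map $H\to U(\s^+)$. So $y=\pi(r)$ is primitive and lies in $\s^+$. By \eqref{coprod} we have
\[ (\pi\otimes\id)\Delta(fu)=u_{(1)}\otimes fu_{(2)}\qquad(f\in F,\ u\in U(\s^+)). \]
The coinvariants of this coaction are $F$, and $r-y$ is coinvariant. Hence $r=y+f$ with $f\in F$, and
\[ \big(y_{(-1)}\otimes y_{(0)}-g\otimes y\big)+\big(\Delta(f)-f\otimes1-g\otimes f\big)=0. \]
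The first bracket lies in $F\otimes\s^+$ and the second in $F\otimes F$, so both vanish.

Evaluate the left factor of the first bracket at $\xi\in X^*$. This gives $y^\xi=0$. Since $n\ge2$, it means that $[y,\xi]=0$. By (M) we get $y=0$.

The vanishing of the second bracket shows that $f$ kills $U(\bb)\h$ and all products of two elements of $U(\s^-)^+$. As $U(\s^-)$ is generated by $X^*$ and $n\ge2$, we get $f=0$.
\end{proof}

\begin{lem}\label{gen}
$H$ is generated by $\Gamma$, $X$ and $Y$.
\end{lem}

\begin{proof}
Let $F'$ be the smallest subalgebra of $F$ that contains $\Gamma$ and $X$ and is stable under $\partial_y$ for $y\in Y$. It suffices to prove $F'=F$.

The algebra $F'$ is $\Z^I$-graded, and it is the sum of its intersections with the $F_\lambda$. The elements $f\in F'$ with $\Delta(f)\in F'\otimes F'$ form a subalgebra containing $\Gamma$ and $X$. This subalgebra is stable under $\partial_y$, by \eqref{dcoprod} and because $y_{(-1)}\otimes y_{(0)}=g_i\otimes y$ for $y\in Y_i$. So $F'$ is a subbialgebra, and its annihilator in $U(\s^-)$ is a graded biideal.

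Suppose that $F'\ne F$. Then this biideal is nonzero, and its nonzero component closest to height zero consists of primitive elements. Hence
\[ \mathfrak a=\{a\in\s^-\mid f(a)=0\text{ for all }f\in F'\} \]
is a nonzero graded subspace. It has no component of height $-1$, because $X\subset F'$. Let $0\ne a\in\mathfrak a$ be homogeneous, with height as close to zero as possible. For $y\in Y$ we have $[y,a]\in\s^-$, and
\[ f([y,a])=f(ya)=-(\partial_yf)(a)=0\qquad(f\in F'). \]
Thus $[y,a]\in\mathfrak a$, and so $[y,a]=0$ by the choice of $a$. This contradicts (M).
\end{proof}

\section{The Hilbert series}\label{hilbert}

It remains to bring in the points. Regard $L_j$ as a right $\s$-module by $w\cdot s=-sw$, and define a coaction of $F$ by $w\cdot b=w_{(-1)}(b)\,w_{(0)}$ for $b\in U(\bb)$. Let $F$ act on $L_j$ by its counit. Since $\varepsilon(\partial_yf)=0$, this and the given action of $\s^+$ make $L_j$ an $H$-module.

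\begin{lem}
Each $L_j$ is a Yetter--Drinfel'd module over $H$. The braiding between two such modules is the flip of super vector spaces.
\end{lem}

\begin{proof}
We check the compatibility condition
\[ a_{(1)}w_{(-1)}\otimes a_{(2)}w_{(0)}=(a_{(1)}w)_{(-1)}a_{(2)}\otimes(a_{(1)}w)_{(0)} \]
on generators $a$ of $H$. For $a\in F$ it holds because $F$ is commutative. For $a=y\in\s^+$ it reads
\[ (yw)_{(-1)}\otimes(yw)_{(0)}=\partial_yw_{(-1)}\otimes w_{(0)}+y_{(-1)}w_{(-1)}\otimes y_{(0)}w_{(0)}. \]
Evaluated at $b\in U(\bb)$, this is \eqref{straighten} applied to $-w$. The last assertion holds because the coaction takes values in $F$, which acts by its counit.
\end{proof}

Let $\Lambda$ be the free abelian group with basis $(\gamma_j)_{j\in J}$. Give $L_l$ the degree $\gamma_l$, and let $\gamma_j$ act on it by $q_{jl}$. Then $W$ is a Yetter--Drinfel'd module over $H\otimes k\Lambda$, with the braiding of definition \ref{defW}. We form the bosonization
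\[ A=\B(W)\#(H\otimes k\Lambda). \]
It is a $\Z^I$-graded Hopf algebra with degree zero part $k(\Gamma\times\Lambda)$.

\begin{thm}\label{structure}
Let $V$ be of Lie type, normalized as in section \ref{lie}. Then $A=\B(V)\#k(\Gamma\times\Lambda)$. In particular $\B(V)$ contains $\B(W)$ as a subalgebra, and as $\Z^I$-graded vector spaces
\[ \B(V)\cong\B(W)\otimes U(\s^-)^*\otimes U(\s^+), \]
where $U(\s^-)^*$ is the graded dual.
\end{thm}

\begin{proof}
The coinvariants of $A$ of height one are $\bigoplus_{i\in T}V_i\oplus\bigoplus_{j\in J}kz_j$. The vector $z_j$ has group degree $g_j\gamma_j$. This element acts on a thick summand by $1+N_j$, by lemma \ref{degone}, and on $z_l$ by $q_{jl}$. For $i\in T$ the element $g_i$ acts on a thick summand by $1+N_i$ and fixes $z_l$. So this braided vector space is $V$.

By lemma \ref{gen} and because $L_j=U(\s^+)z_j$, the algebra $A$ is generated in heights zero and one.

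Let $a\in A$ be homogeneous of height at least two, with $\Delta(a)=a\otimes1+g\otimes a$. Let $p:A\to H\otimes k\Lambda$ be the projection. By lemma \ref{prim} we have $p(a)=0$. Hence $(\id\otimes p)\Delta(a)=a\otimes1$, that is, $a\in\B(W)$. The formula for the coproduct of a bosonization now shows two things: $a$ is primitive in $\B(W)$, and its coaction is $g\otimes a$. The first gives $a\in W$, and the second gives $\s^-a=0$. So $a$ is a linear combination of the $z_j$. These have height one, so $a=0$.

By remark \ref{recog} the algebra of coinvariants of $A$ is $\B(V)$. Finally $A$ is a graded free module over its degree zero part, both on $\B(V)$ and on $\B(W)\otimes F_0\otimes U(\s^+)$. This gives the last assertion.
\end{proof}

\begin{cor}\label{criterion}
Let $V$ be of Lie type. Then $\GK\B(V)<\infty$ if and only if $\s$ and $W$ are finite dimensional and $W$ has a finite root system. In that case
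\[ \GK\B(V)=\dim\s^+_{\bar0}+\dim\s^-_{\bar0}+\GK\B(W), \]
where $\bar0$ denotes the even part.
\end{cor}

\begin{proof}
As $\B(V)$ is generated in height one, its Gelfand--Kirillov dimension is the order of growth of its Hilbert series.

Suppose that one of $\s^+$, $\s^-$, $W$ is infinite dimensional. Each of them is obtained from its lowest part by repeatedly applying $Y$ or $X^*$. So it has a nonzero homogeneous element $w_n$ of height $\pm n$ for every $n\ge1$. The products $w_{n_1}\cdots w_{n_r}$ with $n_1<\dots<n_r$ are linearly independent. For the enveloping algebras this is the PBW theorem. For $\B(W)$ it holds because the quantum symmetrizer of a diagonal braiding sends $w_{n_1}\otimes\dots\otimes w_{n_r}$ to a combination of its permutations, in which it has coefficient one. By theorem \ref{structure}, the dimension of $\B(V)$ in height $n$ is at least the number of partitions of $n$ into distinct parts. Hence $\GK\B(V)=\infty$.

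Suppose now that all three are finite dimensional. If $W$ has an infinite root system, then $\GK\B(V)=\infty$ by proposition \ref{known}(1). Otherwise each factor in theorem \ref{structure} has a PBW basis with finitely many generators, and the orders of growth add up.
\end{proof}

\begin{rem}
Assume that all $q_{ij}$ equal $1$. Then all generators of the PBW basis of \cite{U} for $\B(V)$ have infinite height in the sense of that paper, by its lemma on the height function. Comparing Hilbert series, we find that the number of generators of degree $\beta$ is
\[ \dim\s^+_\beta+\dim\s^-_{-\beta}+\dim W_\beta . \]
\end{rem}

\section{Nichols algebras of finite growth}\label{class}

We return to an arbitrary $V$ as in section \ref{triang}.

\begin{thm}\label{main}
Assume that $q_{ii}\ne-1$ for every thick summand $V_i$. Then $\GK\B(V)<\infty$ if and only if the following conditions hold.
\begin{enumerate}
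\item For $i\in T$ we have $q_{ii}=1$ and $q_{ij}q_{ji}=1$ for all $j\in I$. Moreover $V_i$ has a basis $x_i,y_i$ such that
\[ N_jx_i=0,\qquad N_jy_i=a_{ij}x_i\qquad(j\in I), \]
with scalars $a_{ij}$ and $a_{ii}=2$.
\item The matrix $(a_{ij})_{i,j\in T}$ is the Cartan matrix of a finite dimensional semisimple Lie algebra $\g$.
\item For $i\in T$ and $j\in J$ the scalar $a_{ij}$ is a nonpositive integer.
\item For $j\in J$ let $L_j$ be the simple $\g$-module whose lowest weight takes the value $a_{ij}$ on the $i$-th simple coroot. The space $W=\bigoplus_{j\in J}L_j$, with the diagonal braiding
\[ w\otimes w'\longmapsto q_{jl}\,w'\otimes w\qquad(w\in L_j,\ w'\in L_l), \]
has a finite root system.
\end{enumerate}
In that case $\GK\B(V)=\dim\g-\operatorname{rk}\g+\GK\B(W)$.
\end{thm}

The Dynkin diagram of $W$ is obtained from that of the points by replacing the vertex $j$ with $\dim L_j$ copies, any two of which are joined by an edge labelled $q_{jj}^2$. So condition (4) can be read off from the tables in \cite{H}.

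\begin{rem}\label{left}
Theorem \ref{main} does not solve the problem for all $V$. By lemma \ref{thick} below and corollary \ref{criterion}, what remains undecided are the modules with a thick summand $V_i$ such that $q_{ii}=-1$ and either
\begin{itemize}
\item $q_{ij}q_{ji}\ne1$ for some $j$, or
\item $N_jN_lV_i\ne0$ for some $j,l$.
\end{itemize}
Examples of finite growth of both kinds occur in \cite{AAH,AAM}. Also, when odd summands are present we have not listed the local parts \eqref{local} for which $\s$ and $W$ are finite dimensional.
\end{rem}

\subsection{Proof of theorem \ref{main}}

We first translate corollary \ref{criterion} into Cartan matrices.

\begin{lem}\label{cartan}
Assume that $V$ satisfies condition \textup{(1)}. Then $\GK\B(V)<\infty$ if and only if \textup{(2)}, \textup{(3)} and \textup{(4)} hold, and the formula for $\GK\B(V)$ is valid.
\end{lem}

\begin{proof}
The module $V$ is of Lie type and purely even, with $X_i=kx_i$ and $Y_i=ky_i$. Define $\xi_i\in X_i^*$ by $\xi_i(x_i)=1$, and put $h_i=[y_i,\xi_i]$. By \eqref{local} we have $\alpha_j(h_i)=a_{ij}$. In particular $y_i,h_i,\xi_i$ is an $\mathfrak{sl}_2$-triple. Property (M) shows that $\s^\pm$ are the positive and negative parts of the contragredient Lie algebra with matrix $(a_{ij})_{i,j\in T}$; see \cite[Chapter 1]{K2}.

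Suppose that $\s$ is finite dimensional, and let $i\ne j$ lie in $T$. The vector $y_j$ is a lowest weight vector of weight $a_{ij}$ for the $i$-th triple. So $a_{ij}$ is a nonpositive integer. If $a_{ij}=0$, then $[y_i,y_j]=0$, and taking the bracket with $\xi_j$ gives $a_{ji}=0$. Thus we have a generalized Cartan matrix. It is of finite type by \cite[Proposition 4.9]{K2}, which proves (2).

Conversely, (2) implies that $\s^\pm$ are the nilradicals of two opposite Borel subalgebras of $\g$. In that case the $\s$-module $L_j$ is the simple $\g$-module described in (4). It is finite dimensional if and only if all $a_{ij}$ with $i\in T$ are nonpositive integers. The lemma now follows from corollary \ref{criterion}.
\end{proof}

The theorem follows from lemma \ref{cartan} and the next lemma.

\begin{lem}\label{thick}
Let $\GK\B(V)<\infty$, and let $V_i$ be a thick summand with $q_{ii}\neq-1$. Then $V_i$ satisfies condition \textup{(1)}.
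\end{lem}

\begin{proof}
For every $j\in I$ choose a common eigenvector $v_j\in V_j$ of $\Gamma$.

Suppose that $N_iV_i=0$. As $V_i$ is thick and indecomposable, $N_jV_i\ne0$ for some $j\ne i$. Choose $y\in V_i$ with $N_jy\ne0$ and $N_j^2y=0$. Then $y$, $N_jy$ and $v_j$ span a braided subspace as in proposition \ref{known}(3). This forces $q_{ii}=-1$, contrary to our assumption.

Hence $N_iV_i\ne0$. Decompose $V_i$ into Jordan blocks for $g_i$. Each block is a braided subspace. By proposition \ref{known}(2) we have $q_{ii}=1$, and all blocks have size at most two.

Suppose that there is more than one block. Take a block of size two and an eigenvector from another block. They span a braided subspace, which is the sum of a thick summand and a point. Both act by $g_i$, so this subspace satisfies condition (1) with $a_{12}=a_{11}=2$. It violates (3), and lemma \ref{cartan} gives a contradiction. So $\dim V_i=2$.

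On $V_i$ every $N_j$ is nilpotent and commutes with $N_i\ne0$, so it is a multiple of $N_i$. Choose $y_i\notin\ker N_i$ and put $x_i=\frac12N_iy_i$. Finally, for $j\neq i$ the vectors $v_i,v_j$ span a braided subspace of diagonal type. Since $q_{ii}=1$, proposition \ref{known}(1) gives $q_{ij}q_{ji}=1$.
\end{proof}

\section{Application to pointed Hopf domains}\label{appl}

For domains the hypothesis of theorem \ref{main} holds automatically, so the classification is complete.

\begin{cor}\label{domains}
Let $V$ be a finite dimensional Yetter--Drinfel'd module over an abelian group. Then $\B(V)$ is a domain of finite Gelfand--Kirillov dimension if and only if the summands can be grouped as $V=V'\oplus V''$ so that
\begin{itemize}
\item $c^2$ is the identity on $V'\otimes V''$;
\item $V'$ satisfies conditions \textup{(1)}--\textup{(3)} of theorem \ref{main}, and $q_{ii}=1=q_{ij}q_{ji}$ for all of its summands;
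\item $V''$ is a sum of points, it is of finite Cartan type, and none of its $q_{jj}$ is a root of unity.
\end{itemize}
In that case
\[ \GK\B(V)=\dim\g-\operatorname{rk}\g+\sum_{V_j\subset V',\ j\in J}\dim L_j+n'', \]
where $n''$ is the number of positive roots of $V''$.
\end{cor}

\begin{proof}
We use the following known fact \cite{R,AA}. For a diagonal braiding in which no $q_{jj}$ is a root of unity, the Nichols algebra has finite growth if and only if the braiding is of finite Cartan type. It is then a twist of a tensor product of positive parts of quantized enveloping algebras. In particular it is a domain, and its Gelfand--Kirillov dimension is the number of positive roots.

Let $\B(V)$ be a domain of finite growth. If some $q_{ii}$ were a root of unity different from $1$, a common eigenvector in $V_i$ would be nilpotent. So each $q_{ii}$ is either $1$ or not a root of unity, and theorem \ref{main} applies. Let $V''$ be the sum of the points with $q_{jj}\ne1$, and $V'$ the sum of the other summands. By proposition \ref{known}(1) we have $q_{ij}q_{ji}=1$ whenever $q_{ii}=1$.

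Let $V_j\subset V''$ and suppose that $\dim L_j\ge2$. Then $W$ has two vertices labelled $q_{jj}$ that are joined by $q_{jj}^2$. This contradicts proposition \ref{known}(1). Hence $L_j$ is trivial and $N_j=0$, so $c^2$ is the identity on $V'\otimes V''$. The fact quoted above describes $V''$.

Conversely, assume the three conditions. Then $\B(W)$ is a twist of a polynomial ring over $\B(V'')$. So it is a domain of finite growth, and theorem \ref{main} gives the formula for $\GK\B(V)$. Since $F$ acts on $W$ by its counit, we have
\[ A=\Big(\big(\B(W)\otimes F\big)\rtimes U(\s^+)\Big)\rtimes\Lambda \]
as an algebra. Here $F$ is a Laurent polynomial ring over a polynomial ring, $\s^+$ acts by derivations, and $\Lambda$ is free abelian. Each step preserves the property of being a domain. By theorem \ref{structure} and remark \ref{twist}, $\B(V)$ is a domain.
\end{proof}

Now let $K$ be a coradically graded Hopf algebra that is generated by a finitely generated abelian group $G$ and a finite dimensional Yetter--Drinfel'd module $V$ of skew primitive elements of degree one. Then $K=\B(V)\#kG$. It is a domain of finite Gelfand--Kirillov dimension if and only if $G$ is torsion free and $V$ is as in corollary \ref{domains}. For $J=\emptyset$ and $G=\Gamma$, with all $q_{ij}=1$, this is the Hopf algebra $H$ of section \ref{comult}. It is the smash product of the coordinate ring of a Borel subgroup with the enveloping algebra of the opposite nilradical.

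\section{Examples}\label{examples}

\begin{enumerate}
\item \emph{Two interacting Jordan planes.} Let $V=V_1\oplus V_2$, where $V_i$ has the basis $x_i,y_i$. For $u\in V_i$ put
\[ c(u\otimes x_j)=x_j\otimes u,\qquad c(u\otimes y_j)=(y_j+a_{ji}x_j)\otimes u, \]
with $a_{11}=a_{22}=2$ and $a_{12}=a_{21}=-1$. Here $\g=\mathfrak{sl}_3$. So $\B(V)$ is a domain with Hilbert series
\[ (1-t)^{-4}(1-t^2)^{-2}, \]
and $\GK\B(V)=6$. Both summands are blocks, and $c^2$ is not the identity on $V_1\otimes V_2$. This is the counterexample to \cite[Theorem 7.1]{AAH}.

The relations in heights two and three can be checked without theorem \ref{structure}. Identify $V_1\otimes V_1\otimes V_2$ with $k[e_1,e_2,e_3]/(e_1^2,e_2^2,e_3^2)$, writing $1$ for $y$ and $e$ for $x$ in each factor. Let $s$ exchange $e_1$ and $e_2$. Then
\[ c_1=(1+2e_1)s,\qquad c_2^2=(1-e_2)(1-e_3). \]
On $V_1\otimes V_2$ the operator $1-c^2$ has rank two. So $\B(V)$ has dimension $3+3+6=12$ in height two, as predicted.

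By \cite{HS} the space $(\operatorname{ad}V_1)^2V_2\subset\B(V)$ is isomorphic to the image of
\[ (1+c_1)(1-c_2^2c_1)(1-c_2^2)=(1-c_1c_2^2c_1)(1-c_2^2)+(1-c_2^2)c_1(1-c_2^2). \]
Put $\sigma=e_1e_2+e_1e_3+e_2e_3$. The first summand on the right equals $-\sigma$ and the second equals $\sigma s$. Their sum $\sigma(s-1)$ is zero, because $\sigma(e_1-e_2)=0$. Thus the Serre relation $(\operatorname{ad}V_1)^2V_2=0$ holds. By symmetry so does $(\operatorname{ad}V_2)^2V_1=0$.

\item \emph{Adding points.} Take any semisimple $\g$ and any finite dimensional $\g$-module $M$. Attach one point with label $1$ for each simple summand of $M$, with no edges between the points. This gives a domain of Gelfand--Kirillov dimension $\dim\g-\operatorname{rk}\g+\dim M$. For $\g=\mathfrak{sl}_2\times\dots\times\mathfrak{sl}_2$ these algebras are among the Laestrygonian and Poseidon algebras of \cite{AAH}.

For an example that is not a domain, take $\g=\mathfrak{sl}_3$ and two points with $q_{jj}=q_{ll}=q_{jl}q_{lj}=-1$. Let $\dim L_j=3$ and $\dim L_l=1$. Then $W$ is of Cartan type $D_4$ with parameter $-1$. So $\B(W)$ is finite dimensional, and $\GK\B(V)=6$.

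\item \emph{Lie superalgebras.} Let $(a_{ij})$ be a Cartan matrix of a finite dimensional contragredient Lie superalgebra \cite{K1}, with no zero row. Take two dimensional summands $V_i$ with $N_jx_i=0$ and $N_jy_i=a_{ij}x_i$. Put $q_{ii}=-1$ for the odd simple roots, $q_{ii}=1$ for the even ones, and $q_{ij}q_{ji}=1$. By corollary \ref{criterion}, $\GK\B(V)$ is the number of even roots.

An odd isotropic simple root gives a pale block, and an odd nonisotropic one gives a super Jordan plane. For instance $\mathfrak{sl}(m|n)$ gives Gelfand--Kirillov dimension $m(m-1)+n(n-1)$, and $D(2,1;\alpha)$ gives $6$. The cases of rank two should be compared with the examples of dimension four in \cite{AAM}.

\item \emph{Pale blocks of arbitrary dimension.} Let $V_1$ be the only thick summand, with $q_{11}=-1$, $N_1=0$ and $N_jN_l=0$ for all $j,l$. Let the points satisfy $q_{jj}=\pm1$, and let $q_{ij}q_{ji}=1$ for all $i\ne j$. Assume that $N_j$ has rank $r_j\ge1$ for every $j\in J$.

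By \eqref{local} the root $\alpha_1$ vanishes on $[Y,X^*]$. So (M) gives $\s^+=Y$ and $\s^-=X^*$, and both are odd. The module $L_j$ is the exterior algebra of $Y/\ker N_j$. Hence $\B(W)$ is a quantum linear space in which half of the generators are polynomial, and
\[ \GK\B(V)=\sum_{j\in J}2^{\,r_j-1}. \]
The maps $N_j:Y\to X$ are subject to no condition except that they are nonzero and $V_1$ is indecomposable. So a complete list of the pale braidings of finite growth, up to isomorphism, would have to include the wild problem of classifying tuples of matrices up to simultaneous equivalence.
\end{enumerate}

\end{document}
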